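\documentclass[reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[letterpaper,margin=1in]{geometry}
\usepackage[colorlinks=true,linkcolor=black]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\bC}{\mathbf{C}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\norm}[1]{\lVert#1\rVert}
\DeclareMathOperator{\sech}{sech}

\title{Stationary and stable varifolds with necks at a flat singular point in Euclidean space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct minimal hypersurfaces of Euclidean $\R^4$, smoothly immersed away from one point, whose tangent cone at that point is a hyperplane of multiplicity $2$ and whose link has any prescribed genus $g\ge2$. The genus is carried by catenoidal necks which are present at every scale. The same construction gives stationary integral varifolds in Euclidean $\R^4$, with stable regular part, in which triple junctions accumulate at a flat singular point of density $2$.
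\end{abstract}

\maketitle

\section{Introduction}

Allard's theorem \cite{All} describes a stationary integral varifold near any point where a tangent cone is a plane of multiplicity one. Near a \emph{flat singular point}, that is a singular point where a tangent cone is a plane of higher multiplicity, much less is understood. The recent preprints \cite{OA1,OA2} bound the size of the singular set; our concern is the shape of the varifold near such a point. Becker-Kahn, Minter and Wickramasekera \cite{BMW} prove that near a flat singular point of density $2$ the varifold is a two-valued Lipschitz graph, with two possible exceptions. The point may be a limit of multiplicity one regular points with vertical tangent plane, as on the waist of a catenoid, or it may be a limit of triple junctions.

De Lellis, Hirsch and Spolaor \cite{DHS} showed that both exceptions occur for hypersurfaces when the ambient metric is only $C^{1,\alpha}$, the second one with stable regular part. Together with Lihn \cite{DHLS} they then obtained the first one in a $C^\infty$ metric, and asked whether similar examples exist in Euclidean space. In those works a surface is built first and the metric is adjusted to make it minimal. We prove that both exceptions occur in the Euclidean metric.

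Write $\pi_0=\R^3\times\{0\}\subset\R^4$ and $\bC_\varrho=B_\varrho\times\R$, where $B_\varrho\subset\R^3$. Given an integer $k\ge3$, set
\[
v_j=\big(\cos\tfrac{2\pi j}k,\sin\tfrac{2\pi j}k,0\big),\qquad \Gamma=\bigcup_{j=0}^{k-1}[0,\infty)v_j,\qquad \mu=\frac k8,\qquad h(p)=p_1^2+p_2^2-2p_3^2 .
\]

\begin{theorem}\label{t:one}
For every $k\ge3$ there is a $3$-dimensional integral varifold $V$ in $\bC_1$, stationary for the Euclidean metric, such that:
\begin{enumerate}
\item $V$ is induced, with multiplicity one, by a smooth minimal hypersurface $\Sigma$ properly immersed in $\bC_1\setminus\{0\}$;
\item the unique tangent cone to $V$ at $0$ is $\pi_0$ with multiplicity $2$;
\item for every $\varrho\in(0,1]$, the part of the manifold $\Sigma$ lying in $\bC_\varrho$ is diffeomorphic to the product of an interval and a closed orientable surface of genus $k-1$;
\item there are $a_0>0$ and $a(t)=(a_0+o(1))\,t^2|\log t|^{-1-\mu}$ such that, for each $j$, $a(t)^{-1}(\Sigma-tv_j)$ converges smoothly to the product of a line and a catenoid as $t\downarrow0$.
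\end{enumerate}
In every neighborhood of $0$, $\Sigma$ has infinite Morse index and is not a two-valued graph over $\pi_0$.
\end{theorem}

\begin{theorem}\label{t:two}
For every $k\ge3$ there are an open set $D\subset B_1$, consisting of $k$ disjoint horns around the rays of $\Gamma$ with tips at $0$, and a function $u$ on $B_1\setminus\overline D$, with the following properties. The multiplicity one varifold $V$ formed by $D\times\{0\}$ and the graphs of $u$ and $-u$ is stationary in $\bC_1$ for the Euclidean metric, and:
\begin{enumerate}
\item the three pieces meet at angles $2\pi/3$ along $B_1\cap\partial D\setminus\{0\}$, which is a smooth surface of finite area;
\item the unique tangent cone to $V$ at $0$ is $\pi_0$ with multiplicity $2$;
\item each of the three pieces is a stable minimal hypersurface.
\end{enumerate}
\end{theorem}

Products with $\R^{m-3}$ give examples in every dimension $m\ge3$, with an $(m-3)$-dimensional set of such points.

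The hypersurface of Theorem \ref{t:one} also consists of two graphs $\pm u$ over the complement of $k$ horns. In both theorems there is $a_0>0$ such that
\begin{equation}\label{e:blowup}
\varrho^{-2}|\log\varrho|^{\mu}\,u(\varrho\,\cdot)\longrightarrow a_0h\qquad\text{in }C^\infty_{\rm loc}(\R^3\setminus\Gamma)\text{ as }\varrho\downarrow0 .
\end{equation}
Thus the density, the order of vanishing and the normalized blow-up are the same for all $k$, and they put no bound on the local topology. The genus is visible in \eqref{e:blowup} only through the power of the logarithm. The two graphs cross transversally along a surface asymptotic to the cone $\{h=0\}$ and do not cross near $\Gamma$, so the necks lie in the region of density less than $2$.

The Euclidean flat singular points of hypersurfaces with density $2$ that we know of in the literature are two-valued graphs, see for instance \cite{SW,FMM}. In codimension two, \cite{BMW} points out the variety $z_1^2=z_2^3z_3$, which is a two-valued graph but not a Lipschitz one. Theorem \ref{t:one} shows that the topological condition of \cite{BMW} can fail at every scale around a flat singular point of a Euclidean hypersurface, and that density $2$ flat singular points of infinite index exist. Theorem \ref{t:two} shows that the graphical structure obtained for stable hypersurfaces in \cite{MW,Bel} can fail, in arbitrarily small neighborhoods of a flat point, once triple junctions of finite $\mathcal H^{m-1}$ measure are allowed. As far as we know, this had not been shown even for smooth metrics, cf.\ \cite{DHLS}.

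We do not answer the question of \cite{DHLS} in full. The examples of \cite{DHS,DHLS} have infinitely many separate necks, hence infinite topology. Our necks form $k$ continuous families, so the topology is finite, though arbitrarily large. We leave open whether infinite topology can occur in Euclidean space.

\subsection{Strategy of the proof}
By reflection, it suffices to find a minimal hypersurface meeting $\pi_0$ at the constant angle $\pi/2$ or $\pi/3$. Near a ray of $\Gamma$, its slice at distance $t$ from the origin is close to a piece of a two-dimensional catenoid with waist $a(t)$. Away from $\Gamma$ it is close to the graph of the Newtonian potential of a source proportional to $a$ on $\Gamma$. Matching the two gives a nonlocal equation for $a$, which we solve in Section \ref{s:radius}. In Section \ref{s:gluing} we improve the glued surface until its error vanishes to any prescribed order at $0$.

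The main difficulty is that the slices are unstable. The Jacobi operator therefore has solutions which oscillate along the necks with wavelength comparable to $a(t)$, and barriers are not available. In Section \ref{s:linear} we show, with a Rellich-type multiplier, that these oscillations can be controlled in spaces with a sufficiently strong weight at the origin. A contraction argument in Section \ref{s:construction} then concludes.

Several ingredients come from earlier work. Sz\'ekelyhidi \cite{Sz} glues rescaled cross-sections along a line, at a scale dictated by a Jacobi field, for strictly stable cones of multiplicity one. Matching catenoids with logarithmic singularities of Jacobi fields is the basis of the doubling method of Kapouleas \cite{Kap}. Solving in weighted spaces at a singular point follows \cite{CHS}. Resonances along thin tubes appear in \cite{MP}, and necks that pinch while two sheets converge to a double plane appear, for mean curvature flow, in \cite{CS}.

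\subsection{Notation}
\begin{itemize}
\item Points of $\R^4$ are $(p,z)$ with $p\in\R^3$, and $\rho=|p|$. The graph of $u$ is $\bG_u$.
\item We write $p=(t,x)\in\R\times\R^2$ and let $\cK=\{|x|<t/k\}$, a cone around $v_0$.
\item $\mathfrak G$ is the group generated by the rotation of angle $2\pi/k$ about the $p_3$-axis and by $(t,x)\mapsto(t,-x)$. It acts trivially on $z$. All sets and functions are $\mathfrak G$-invariant and all maps are equivariant. Definitions given in $\cK$ are extended to the $k$ disjoint copies of $\cK$ by symmetry.
\item $r$ is a smooth, positive, $1$-homogeneous function on $\R^3\setminus\Gamma$, equal to $|x|$ in $\cK$. It is comparable to the distance from $\Gamma$.
\item $\chi_0:\R\to[0,1]$ is smooth, equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$.
\end{itemize}
Constants may depend on $k$. We work near the origin, shrink the neighborhood finitely many times without comment, and dilate at the end.

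\section{The models}

\subsection{The contact angle problem}
Let $M$ be a hypersurface with boundary in $\pi_0$, unit normal $N$, mean curvature $H$ and second fundamental form $A$. Along $\partial M$ let $n$ be the inner conormal and write $e_4=\cos\beta\,N+\sin\beta\,n$, with $0<\beta<\pi$. We will solve
\begin{equation}\label{e:problem}
H=0\ \text{ on }M,\qquad \beta=\beta_0\ \text{ on }\partial M,
\end{equation}
with $\beta_0=\pi/2$ for Theorem \ref{t:one} and $\beta_0=\pi/3$ for Theorem \ref{t:two}.

Let $\Psi$ be a variation field, horizontal along $\partial M$, and let $\psi=\Psi\cdot N$. On $\partial M$ we have $\Psi=\psi N-\psi\cot\beta\,n+W$ with $W$ tangent to $\partial M$. The normal varies by $-\nabla\psi+D_{\Psi^\top}N$, and so
\begin{equation}\label{e:linearization}
\delta H=L\psi+\partial_{\Psi^\top}H,\qquad \delta\beta=\cB\psi+\partial_W\beta,
\end{equation}
where $L=\Delta_M+|A|^2$, $\cB=\partial_n+\mathfrak q$ and $\mathfrak q=\cot\beta\;n\cdot D_nN$. For compactly supported $\varphi$,
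\begin{equation}\label{e:Q}
Q(\varphi,\psi):=\int_M\big(\nabla\varphi\cdot\nabla\psi-|A|^2\varphi\psi\big)-\int_{\partial M}\mathfrak q\,\varphi\psi=-\int_M\psi\,L\varphi-\int_{\partial M}\psi\,\cB\varphi .
\end{equation}

\subsection{The catenoid and the floating disk}
Define $\tau_0\ge0$ by $\tanh\tau_0=\cos\beta_0$, and let $Z=[\tau_0,\infty)\times\mathbb S^1$. For $a>0$ and $(\tau,\vartheta)\in Z$ put $x=\frac a2e^\tau(\cos\vartheta,\sin\vartheta)$ and
\[
c_a(x)=\Big(a\cosh\tau\,\frac x{|x|},\ a(\tau-\tau_0)\Big)=\Big(x+\frac{a^2x}{4|x|^2},\ a\log\frac{2|x|}a-a\tau_0\Big).
\]
This piece of catenoid has normal $N_0=(-\sech\tau\;x/|x|,\tanh\tau)$ and meets $\{z=0\}$ at the angle $\beta_0$. Together with its mirror image it forms a full catenoid if $\beta_0=\pi/2$. If $\beta_0=\pi/3$ and we add the flat disk spanning its boundary, we get the floating disk of \cite{DHS}.

Its metric is $a^2\cosh^2\tau\,(d\tau^2+d\vartheta^2)$. Its operators $L$ and $\cB$ are $(a\cosh\tau)^{-2}L_0$ and $(a\cosh\tau_0)^{-1}\cB_0$, where
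\[
L_0=\partial_\tau^2+\partial_\vartheta^2+2\sech^2\tau,\qquad \cB_0=\partial_\tau+\tanh\tau_0 .
\]
Dilations give the solution $\zeta=(\tau-\tau_0)\tanh\tau-1$ of $L_0\zeta=0$, $\cB_0\zeta=0$. With $\nabla_Z=(\partial_\tau,\partial_\vartheta)$, set
\[
Q_0(\varphi,\psi)=\int_Z\big(\nabla_Z\varphi\cdot\nabla_Z\psi-2\sech^2\tau\,\varphi\psi\big)-\tanh\tau_0\int_{\partial Z}\varphi\psi,\qquad
\norm\varphi_Z^2=\int_Z|\nabla_Z\varphi|^2+\int_{\partial Z}\varphi^2 .
\]
Integrating in $\tau$ we get, for $T\ge2$,
\begin{equation}\label{e:poincare}
\int_{Z\cap\{\tau\le T\}}\varphi^2\le CT^2\norm\varphi_Z^2 .
\end{equation}
We call a function \emph{even} if it is $\pi$-periodic in $\vartheta$. The slices of $\mathfrak G$-invariant functions are even. The next lemma is proved in Appendix \ref{a:slice}.

\begin{lemma}\label{l:slice}
\begin{enumerate}
\item[(i)] There are $\xi,\xi^*\in C_c^\infty([\tau_0,\infty))$ and $c>0$ such that the operator $\cJ\varphi=\varphi-\xi\int_Z\xi^*\varphi$ satisfies $Q_0(\varphi,\cJ\varphi)\ge c\norm\varphi_Z^2$ for all even $\varphi\in C^\infty_c(Z)$.
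\item[(ii)] There is a linear map which assigns to even $f\in C_c^\infty(Z)$ and $g\in C^\infty(\partial Z)$ an even solution of $L_0\psi=f$, $\cB_0\psi=g$. If $f$ is supported in $\{\tau\le T\}$ with $T\ge2$, then
$\norm\psi_{C^j(\{\tau\le T\})}\le C_jT^2(\norm f_{C^j}+\norm g_{C^{j+1}})$ for every $j$.
\end{enumerate}
\end{lemma}

\subsection{Weighted classes}
Let $E=p\cdot\nabla$. For $U\subset\R^3\setminus\Gamma$ we write $f\in\cS^\nu(U)$ if, on the part of $U$ in some neighborhood of $0$,
\[
r^i|\nabla^iE^jf|\le C_{i,j,\epsilon}\,\rho^{\nu-\epsilon}\qquad\text{for all }i,j\ge0\text{ and }\epsilon>0 .
\]
For a function of $t$ alone this means $|(t\partial_t)^jf|\le C_{j,\epsilon}t^{\nu-\epsilon}$. Logarithmic factors are thus ignored. We have $\cS^\nu\cS^{\nu'}\subset\cS^{\nu+\nu'}$. A smooth function of an element of $\cS^0$, whose values stay in a compact subset of the domain of the function, is again in $\cS^0$. The commuting operators $E$ and $r\nabla$ preserve $\cS^\nu$. So does $t\partial_t=E-x\cdot\nabla_x$ in $\cK$, hence
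\begin{equation}\label{e:dt}
\partial_t\,\cS^\nu\subset\cS^{\nu-1}\qquad\text{in }\cK .
\end{equation}

The gluing takes place at distance $b(t)=t^{5/4}$ from $\Gamma$. The \emph{inner region} $I$ is the part of the $k$ cones where $r\le2b$. The \emph{outer region} $O$ is the complement of the part of the cones where $r<b$. We set $\chi=\chi_0(r/b)$ in the cones and $\chi=0$ elsewhere. Then $\chi\in\cS^0$, $r\in\cS^{5/4}(I)$ and $r^{-1}\in\cS^{-5/4}(O)$.

\subsection{The base}
For an integer $J\ge0$ let $G_J(p,p')$ be $|p-p'|^{-1}$ minus its Taylor polynomial of degree $J$ at $p=0$. The subtracted polynomial is harmonic in $p$. The kernel $G_J$ is homogeneous of degree $-1$, and
\begin{equation}\label{e:kernel}
|G_J(p,p')|\lesssim\begin{cases}|p|^J|p'|^{-J-1}&\text{if }|p'|\le|p|/2,\\ |p|^{J+1}|p'|^{-J-2}&\text{if }|p'|\ge2|p|,\\ |p-p'|^{-1}&\text{otherwise.}\end{cases}
\end{equation}
For $q$ defined on $(0,\infty)$ and $F$ defined on $\R^3\setminus\{0\}$ set
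\[
P_Jq(p)=-\frac12\sum_{j}\int_0^\infty G_J(p,t'v_j)\,q(t')\,dt',\qquad \Pi_JF(p)=-\frac1{4\pi}\int G_J(p,p')F(p')\,dp' .
\]
Away from the origin, $\Delta\Pi_JF=F$ and $\Delta P_Jq$ is the measure with density $2\pi q$ on $\Gamma$.

\begin{lemma}\label{l:potential}
Let $J<\nu<J+1$, and let $q\in\cS^\nu$ and $F\in\cS^{\nu-2}$ be smooth away from the origin, with bounded support. Then $v=P_Jq+\Pi_JF$ belongs to $\cS^\nu(O)$, and
\begin{equation}\label{e:expansion}
v(t,x)-v(t,0,b(t))-q(t)\log(r/b)\in\cS^{\nu+1/4}(I\cap O).
\end{equation}
The same holds with $\nu=J=2$ and $F=0$ if $|(t\partial_t)^jq|\le C_jt^2|\log t|^{-1-\mu}$ near $0$ for all $j$.
\end{lemma}

\begin{proof}
By homogeneity, $E^jv=P_J((t\partial_t)^jq)+\Pi_J((E+2)^jF)$. In both cases \eqref{e:kernel} then gives
\[
|E^jv|\lesssim\rho^{\nu-\epsilon}(1+|\log(r/\rho)|).
\]
Interior estimates on balls of radius comparable to $r$ yield $v\in\cS^\nu(O)$.

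In $\cK$ the function $w=v-q\log(r/t)$ satisfies $\Delta w=F-\partial_t^2(q\log(r/t))$ in the sense of distributions, also across the axis. The right hand side and its $E$-derivatives are $O(\rho^{\nu-2-\epsilon}(1+|\log(r/t)|))$. Interior $W^{2,4}$ estimates on balls of radius comparable to $t$ therefore give $|\nabla E^jw|\lesssim\rho^{\nu-1-\epsilon}$ on $\{|x|\le t/(2k)\}$. Applying interior estimates at scale $r$ to $\nabla E^jw$, we get $\nabla w\in\cS^{\nu-1}(I\cap O)$. The left hand side of \eqref{e:expansion} equals $w(t,x)-w(t,0,b)$, which is the integral of $\nabla_xw$ along a path of length $O(b)$ in the annulus $\{b\le|x|\le2b\}$. Writing $x=b(t)y$, so that the path does not depend on $t$, we obtain \eqref{e:expansion}.
\end{proof}

We will need the value of the potential at the gluing distance:
\[
T_Jq(t):=P_Jq(t,0,b(t))=\int_0^\infty m_J(\lambda,t^{1/4})\,q(\lambda t)\,d\lambda,\qquad m_J(\lambda,\varepsilon)=-\frac12\sum_jG_J\big((1,0,\varepsilon),\lambda v_j\big).
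\]
The kernel $m_J$ is holomorphic in $\varepsilon$ for $|\varepsilon|$ small and $|\arg\varepsilon|\le1/4$. In that range its definition gives the following.
\begin{enumerate}
\item[(K1)] Each $(\varepsilon\partial_\varepsilon)^im_J$ is $O(\lambda^{-J-1})$ for $\lambda\le1/2$ and $O(\lambda^{-J-2})$ for $\lambda\ge2$.
\item[(K2)] For $1/2\le\lambda\le2$, the function $m_J+\frac12((1-\lambda)^2+\varepsilon^2)^{-1/2}$ is smooth up to $\varepsilon=0$. Moreover $|(1-\lambda)^2+\varepsilon^2|\ge(1-\lambda)^2+\frac12|\varepsilon|^2$.
\end{enumerate}
In particular, locally uniformly in $\nu\in(J,J+1)$,
\begin{equation}\label{e:T-bound}
\int_0^\infty|m_J|\lambda^\nu d\lambda\le\log\frac1{|\varepsilon|}+C,\qquad \int_0^\infty|(\varepsilon\partial_\varepsilon)^im_J|\lambda^\nu d\lambda\le C_i\quad(i\ge1).
\end{equation}

\section{The radius of the necks}\label{s:radius}

We choose $a(t)$ so that, at distance $b$ from $\Gamma$, the potential $P_2a$ agrees with the height of $c_{a(t)}$ up to a higher power of $t$.

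\begin{proposition}\label{p:radius}
There are $a_0>0$ and a smooth function $a\ge0$ on $(0,\infty)$, with bounded support, such that as $t\downarrow0$
\begin{gather}
a(t)=(a_0+o(1))\,t^2|\log t|^{-1-\mu},\qquad |(t\partial_t)^j\log a|\le C_j\quad(j\ge1),\label{e:a}\\
T_2a-a\Big(\log\frac{2b}a-\tau_0\Big)\in\cS^{5/2}.\label{e:matching}
\end{gather}
Moreover, as $\rho\downarrow0$,
\begin{equation}\label{e:Pa}
P_2a(p)=a(\rho)\Big(|\log\rho|\,h(p/\rho)+\log(r/\rho)+o(|\log\rho|)\Big).
\end{equation}
\end{proposition}

\begin{proof}
\emph{Step 1: the equation.} Put $t=e^{-s}$, $\lambda=e^{-\sigma}$ and $a=t^2\gamma(s)$. Since $k\ge3$, we have $\frac14\sum_j(3(p\cdot v_j)^2-|p|^2)=\mu h(p)$. Hence
\begin{equation}\label{e:quadratic}
-\tfrac12\textstyle\sum_jG_2(p,t'v_j)=\mu h(p)\,t'^{-3}+O(\rho\,t'^{-2})\qquad\text{for }t'\le\rho/2 .
\end{equation}
Define $\kappa(\sigma,\varepsilon)=\lambda^3m_2(\lambda,\varepsilon)-\mu(1-2\varepsilon^2)\mathbf 1_{\{\sigma>0\}}$. With $\varepsilon=e^{-s/4}$ we get
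\begin{equation}\label{e:T2}
t^{-2}T_2a=\mu(1-2\varepsilon^2)\int_s^\infty\gamma+\int_\R\kappa(\sigma,\varepsilon)\gamma(s+\sigma)\,d\sigma .
\end{equation}
By \eqref{e:quadratic} and (K1), $\kappa$ and $\varepsilon\partial_\varepsilon\kappa$ are $O(e^{-|\sigma|})$ for $|\sigma|\ge\log2$. Together with (K2) this gives, for complex $\varepsilon$ as above,
\begin{equation}\label{e:kappa}
\int\kappa\,d\sigma=\log\varepsilon+O(1),\qquad \int|\kappa|\,d\sigma\le\log\frac1{|\varepsilon|}+C,\qquad \int\big(|\sigma\kappa|+|\varepsilon\partial_\varepsilon\kappa|\big)e^{|\sigma|/2}d\sigma\le C .
\end{equation}

We work in the strip $\{|\operatorname{Im}s|<1\}$ and replace $s$, in the coefficients, by $\ell(s)=\log(e^{\ell_0}+e^s+e^{-s})$, where $\ell_0$ is large. We have $|\operatorname{Im}\ell|<1$, $|\ell'|\le C$ and $\operatorname{Re}\ell=\max\{\ell_0,|\operatorname{Re}s|\}+O(1)$. We look for $\gamma$ of the form
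\[
\gamma=\frac1\omega\exp\Big(-\mu\int_0^s\frac1\omega\Big),\qquad\text{so that}\qquad(\omega\gamma)'=-\mu\gamma,
\]
where $\omega$ solves
\begin{equation}\label{e:omega}
\omega=\tfrac34\ell+\log2-\tau_0-\log\gamma-\int_\R\kappa\big(\sigma,e^{-\ell(s)/4}\big)\frac{\gamma(s+\sigma)}{\gamma(s)}\,d\sigma .
\end{equation}

\emph{Step 2: a contraction.} Write $\omega=\ell y$. We let $y$ range over the functions which are holomorphic in the strip, real on $\R$, and satisfy $|y-1|\le1/10$, with the uniform distance. In this step constants do not depend on $\ell_0$. We have $|\log\gamma|\le C\log|\ell|$ and
\begin{equation}\label{e:ratio}
\frac{\gamma(s+\sigma)}{\gamma(s)}=\frac{y(s)}{y(s+\sigma)}\,e^{d},\qquad d=-\int_s^{s+\sigma}\Big(\frac{\ell'}\ell+\frac\mu\omega\Big),\qquad|d|\le\frac{C|\sigma|}{\ell_0}.
\end{equation}
The Lipschitz constants of $\log\gamma(s)$ and of $d$ as functions of $y$ obey the same bounds. By \eqref{e:kappa}, equation \eqref{e:omega} takes the form
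\begin{equation}\label{e:y}
y(s)=1-\frac1{\ell(s)}\int_\R\kappa\,\Big(\frac{y(s)}{y(s+\sigma)}-1\Big)d\sigma+\frac{\mathfrak r(y)(s)}{\ell(s)},
\end{equation}
where $\mathfrak r(y)(s)$ and its Lipschitz constant in $y$ are bounded by $C\log|\ell(s)|$. As $\ell_0\to\infty$ we have $|\ell|^{-1}\int|\kappa|\le\frac14+o(1)$. The term in parentheses is at most $2/9$ in modulus and has Lipschitz constant at most $5/2$. For $\ell_0$ large, the right hand side of \eqref{e:y} is therefore a contraction of our set of functions into itself. We fix such an $\ell_0$ and take the fixed point.

\emph{Step 3: asymptotics.} By Cauchy's estimates all derivatives of $y$ are bounded on $\R$, and so are the derivatives of $\log\gamma$. In particular the term in parentheses in \eqref{e:y} is $O(|\sigma|)$, so $\omega=s+O(\log s)$ as $s\to+\infty$. It follows that $\int_0^s\omega^{-1}-\log s$ converges, which proves \eqref{e:a}. It also follows that $\omega\gamma\to0$, hence $\omega\gamma=\mu\int_s^\infty\gamma$.

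Now multiply \eqref{e:omega} by $\gamma$, compare with \eqref{e:T2}, and use $\log(2b/a)=\frac34s+\log2-\log\gamma$. The discrepancy comes from the term $2\mu\varepsilon^2\int_s^\infty\gamma$ and from $\ell-s=O(e^{-\operatorname{Re}s})$. By \eqref{e:kappa} it is $O(e^{-\operatorname{Re}s/2})$ in the strip as $\operatorname{Re}s\to+\infty$. It is holomorphic, so \eqref{e:matching} follows from Cauchy's estimates.

By \eqref{e:ratio}, $a(\lambda t)\le Ca(t)\max\{\lambda^{3/2},\lambda^{5/2}\}$. We may thus replace $a$ by $\chi_0a$. This changes $P_2a$ by a function which is harmonic and $O(\rho^3)$ near $0$, and does not affect \eqref{e:matching}.

To prove \eqref{e:Pa}, split the integral defining $P_2a$ at $t'=\rho/2$ and $t'=2\rho$. By \eqref{e:quadratic}, the first part is $(\omega\gamma)(|\log\rho|)\,h(p)+O(a(\rho))$. The second is $a(\rho)\log(r/\rho)+O(a(\rho))$, because $|ta'|\le Ca$. The third is $O(a(\rho))$ by \eqref{e:kernel}.
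\end{proof}

\section{The gluing}\label{s:gluing}

\subsection{The first approximation}
In $\cK$ we define $(\tau,\vartheta)$ by $x=\frac12a(t)e^\tau(\cos\vartheta,\sin\vartheta)$. Let $\Omega$ be a small punctured ball of $\R^3$ from which the $k$ horns $\{|x|<\frac12e^{\tau_0}a(t)\}$ are removed. We write $\partial\Omega$ for its boundary $\{\tau=\tau_0\}$, which is part of $\Omega$. On $\Omega$ we have $r^{-1}\in\cS^{-2}$, and $\tau\lesssim|\log t|$ in $\cK$.

A dot denotes the $t$-derivative at fixed $(\tau,\vartheta)$, while $\partial_t$ is taken at fixed $x$:
\begin{equation}\label{e:dot}
\dot f=\partial_tf+\frac{a'}a\,\partial_\tau f .
\end{equation}
By \eqref{e:a}, $f\in\cS^\nu(\Omega\cap\cK)$ if and only if all its derivatives in the coordinates $(\log t,\tau,\vartheta)$ are $O(t^{\nu-\epsilon})$ for every $\epsilon>0$. We define $\cS^\nu(\partial\Omega)$ in the same way.

The first approximation is
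\[
X_0(p)=\chi\,\big(t,c_{a(t)}(x)\big)+(1-\chi)\big(p,P_2a(p)\big),\qquad p\in\Omega .
\]
By Lemma \ref{l:potential} and \eqref{e:matching},
\begin{equation}\label{e:X0}
X_0-(p,0)\in\cS^2(\Omega),\qquad X_0-\big(t,c_{a(t)}(x)\big)\in\cS^{9/4}(\Omega\cap I).
\end{equation}

Fix a smooth function $\eta(\tau)\in[0,1]$, equal to $0$ near $\tau_0$ and to $1$ for $\tau\ge\tau_0+1$, and set $\eta=1$ outside the cones. Regarding $N_0$ as a vector of $\R^4$ with no $t$-component, let
\[
\Xi=\big(0,-(1-\eta)x/|x|,\eta\big),\qquad Y=\frac{\Xi}{\chi\,\Xi\cdot N_0+1-\chi},\qquad X_\phi=X_0+\phi Y .
\]
The denominator is bounded away from zero. The field $Y\in\cS^0$ is horizontal on $\partial\Omega$, so $X_\phi(\partial\Omega)\subset\pi_0$. Up to terms in $\cS^{3/2}$, we have $Y\cdot N_0=1$ on $I$ and $Y=e_4$ on $O$. The errors in \eqref{e:problem} are measured by
\[
\mathcal M(\phi)=r^2H(X_\phi)\ \text{ on }\Omega,\qquad \mathcal A(\phi)=r\big(\beta(X_\phi)-\beta_0\big)\ \text{ on }\partial\Omega .
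\]

Consider the scaled jet $\mathbf jX=(\nabla X,r\nabla^2X)$. Then $rH(X)=\mathcal F(\mathbf jX)$ for a fixed smooth function $\mathcal F$ on the jets of immersions. Let $\mathbf j^f$ be the jet of $p\mapsto(p,0)$. At a point $(t_0,x)\in\Omega\cap\cK$ let $\mathbf j^c$ be the jet of the minimal cylinder $(t,x)\mapsto(t,c_{a(t_0)}(x))$. The jet $\mathbf j^c$ is a function of $(\tau,\vartheta)$ with bounded derivatives. It stays in a compact set of jets of immersions, and $\mathbf j^c-\mathbf j^f\in\cS^{3/4}(O\cap\cK)$. By \eqref{e:dt} and \eqref{e:X0},
\begin{equation}\label{e:jet0}
r(\mathbf jX_0-\mathbf j^c)\in\cS^{9/4}(\Omega\cap I),\qquad r(\mathbf jX_0-\mathbf j^f)\in\cS^2(O).
\end{equation}
Consequently, for every $\phi\in\cS^{9/4}(\Omega)$,
\begin{equation}\label{e:jets}
\mathbf jX_\phi-\mathbf j^c\in\cS^{1/4}(\Omega\cap\cK),\qquad \mathbf jX_\phi-\mathbf j^f\in\cS^{3/4}(O).
\end{equation}
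In particular $X_\phi$ is an immersion near $0$, and its metric is comparable to the Euclidean metric of $\Omega$.

Since $\mathcal F(\mathbf j^c)=0$, \eqref{e:jet0} gives $\mathcal M(0)\in\cS^{9/4}$ on $I$, and in the same way $\mathcal A(0)\in\cS^{9/4}$. Outside $I$, $X_0$ is the graph of a harmonic function, so $\mathcal M(0)\in r^{-1}\cS^4\subset\cS^{11/4}$ there. Hence
\begin{equation}\label{e:first-error}
\mathcal M(0)\in\cS^{9/4}(\Omega),\qquad\mathcal A(0)\in\cS^{9/4}(\partial\Omega).
\end{equation}

\subsection{The iterative improvement}

\begin{proposition}\label{p:approx}
For every $n$ there is $\phi\in\cS^{9/4}(\Omega)$ with $\mathcal M(\phi)\in\cS^n(\Omega)$ and $\mathcal A(\phi)\in\cS^n(\partial\Omega)$.
\end{proposition}

\begin{proof}
Let $\nu\ge9/4$ with $J<\nu<J+1$. Suppose that $\phi\in\cS^{9/4}$ and that $f=-\mathcal M(\phi)$ and $g=-\mathcal A(\phi)$ are in $\cS^\nu$. We will find $\psi\in\cS^\nu$ such that the errors of $\phi+\psi$ are in $\cS^{\nu+1/4}$. Starting from \eqref{e:first-error} and using the exponents $\nu=\frac94+\frac i5$, none of which is an integer, this proves the proposition. We write $\equiv$ for equality modulo $\cS^{\nu+1/4}$.

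\emph{Step 1: linearization.} For $\psi\in\cS^\nu$,
\[
\mathcal M(\phi+\psi)-\mathcal M(\phi)=\int_0^1D\mathcal F(\mathbf jX_{\phi+\theta\psi})\,[\,r\,\mathbf j(\psi Y)]\,d\theta,\qquad r\,\mathbf j(\psi Y)\in\cS^\nu .
\]
By \eqref{e:jets} we may evaluate $D\mathcal F$ at $\mathbf j^c$ on $I$ and at $\mathbf j^f$ on $O$. The result is $r^2$ times the Jacobi operator of the cylinder, or of the plane, applied to the normal component of $\psi Y$. On $I$ the term $r^2\partial_t^2(\psi Y)$ lies in $\cS^{\nu+1/2}$ by \eqref{e:dt}. The angle is treated in the same way. With $\varsigma=r/(a\cosh\tau)=(1+e^{-2\tau})^{-1}$ we obtain
\[
\mathcal M(\phi+\psi)-\mathcal M(\phi)\equiv\mathcal L\psi,\qquad\mathcal A(\phi+\psi)-\mathcal A(\phi)\equiv\varsigma\cB_0\psi,
\]
where
\[
\mathcal L\psi\equiv\varsigma^2L_0\psi+r^2\partial_t^2\psi\ \text{ in }\cK,\qquad \mathcal L\psi\equiv\varsigma^2L_0\psi\ \text{ on }I,\qquad\mathcal L\psi\equiv r^2\Delta\psi\ \text{ on }O .
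\]
These expressions agree modulo $\cS^{\nu+1/4}$ where the regions overlap.

\emph{Step 2: solving on the slices.} Let $\chi_\cK=\chi_0(4kr/t)$, extended by zero outside the cones. For each $t$ we solve $L_0\psi_1=\varsigma^{-2}\chi_\cK f$, $\cB_0\psi_1=\varsigma^{-1}g$ with Lemma \ref{l:slice}(ii). The solution operator does not depend on $t$, and we may take $T\lesssim|\log t|$. Hence $\psi_1\in\cS^\nu(\Omega\cap\cK)$.

Where $\chi_\cK=1$ we have $f-\mathcal L\psi_1\equiv-r^2\partial_t^2\psi_1$, and elsewhere $r$ is comparable to $\rho$. Therefore
\[
f-\mathcal L(\chi_\cK\psi_1)\equiv r^2F\qquad\text{for some }F\in\cS^{\nu-2}.
\]
On $I$ we have $r^2F\equiv0$. So we may multiply $F$ by $1-\chi$, cut it off outside a small ball and extend it by zero.

\emph{Step 3: correcting the base and the radius.} For $q\in\cS^\nu$ to be chosen, set
\[
v=P_Jq+\Pi_JF,\qquad\psi_2=\chi\,q(t)\zeta+(1-\chi)v\in\cS^\nu .
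\]
On $I\cap O$ we have $\zeta-\log(r/b)-\Lambda\in\cS^{3/2}$, where
\[
\Lambda(t)=\log(2b/a)-\tau_0-1=\big(\tfrac34+o(1)\big)|\log t|.
\]
By \eqref{e:expansion}, we get $v\equiv q\zeta$ on $I\cap O$ provided that, for small $t$,
\begin{equation}\label{e:scalar}
\Lambda q-T_Jq=q_0,\qquad\text{where }q_0(t)=\Pi_JF(t,0,b(t))\in\cS^\nu .
\end{equation}
In that case $\mathcal L\psi_2\equiv0\equiv r^2F$ on $I$, $\mathcal L\psi_2\equiv r^2\Delta v=r^2F$ on $O$, and $\cB_0\psi_2=0$. Thus $\psi=\chi_\cK\psi_1+\psi_2$ is the required correction.

It remains to solve \eqref{e:scalar}. Let $S=\chi_0(t/t_1)\Lambda^{-1}T_J$, and let $\norm q=\sup t^{-\nu'}|q|$ with $\frac{J+\nu}2\le\nu'<\nu$. By \eqref{e:T-bound} with $\varepsilon=t^{1/4}$, the norm of $S$ is at most $\frac13+o(1)$ as $t_1\downarrow0$, uniformly in $\nu'$. Fix $t_1$ so that it is at most $\frac12$. Again by \eqref{e:T-bound}, the iterated commutators of $S$ with $t\partial_t$ are bounded. For each $j$, $S$ is therefore a contraction for the norm $\sum_{i\le j}\delta^i\norm{(t\partial_t)^iq}$ if $\delta$ is small. Hence $q=\sum_{i\ge0}S^i\big(\chi_0(t/t_1)\Lambda^{-1}q_0\big)$ belongs to $\cS^\nu$, has bounded support, and solves \eqref{e:scalar} for $t\le t_1$.
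\end{proof}

\section{The linear estimate}\label{s:linear}

Let $\phi\in\cS^{9/4}(\Omega)$. We identify $M=X_\phi(\Omega)$ with $\Omega$, and we let $L$, $\cB$ and $Q$ be as in \eqref{e:linearization} and \eqref{e:Q}. Norms without a subscript are taken in $L^2$. Test functions need not vanish on $\partial\Omega$.

\begin{proposition}\label{p:linear}
There is $\nu_0$, independent of $\phi$, with the following property. For every integer $\nu\ge\nu_0$ there are $\rho_1,C>0$ such that
\begin{equation}\label{e:apriori}
\norm{\rho^{\nu-1}\varphi}+\norm{\rho^\nu\varphi}_{L^2(\partial M)}\le C\norm{\rho^{\nu+1}L\varphi}
\end{equation}
for every $\mathfrak G$-invariant $\varphi\in C_c^\infty(\Omega\cap B_{\rho_1})$ with $\cB\varphi=0$.
\end{proposition}

\begin{proof}
We will choose a small $\delta>0$, then $\nu$, then $\rho_1$. Constants called $C_0$ do not depend on $\phi$, $\delta$ or $\nu$. Constants called $C$ may depend on them, but not on $\rho_1$. The symbol $o(1)$ refers to $\rho_1\downarrow0$. Set
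\[
\mathcal R=\norm{\rho^{\nu-1}\varphi}^2+\norm{\rho^{\nu+1}L\varphi}^2 .
\]

\emph{Step 1: localization.} On $O$, by \eqref{e:jets}, the metric of $M$ is Euclidean up to $o(1)$ and $|A|\lesssim\rho^{-1/2-\epsilon}=o(1/\rho)$. Caccioppoli's inequality gives
\begin{equation}\label{e:cacc}
\int_{\{r\ge\delta\rho/4\}}\rho^{2\nu}|\nabla\varphi|^2\le C\mathcal R .
\end{equation}
Consider, in the single cone $\cK$, the function $w=\chi_0(2r/(\delta t))\varphi$. It is supported in $\{r\le\delta t\}$ and satisfies $\cB w=0$ and $\norm{\rho^{\nu+1}Lw}^2\le C\mathcal R$.

Use the coordinates $(t,\tau,\vartheta)$, put $R=a\cosh\tau$, and write $\mathbf D\psi=(\nabla_Z\psi,R\dot\psi)$. The volume element of $M$ is comparable to $R^2\,dt\,d\tau\,d\vartheta$. We have $Q(w,\psi)=\int\mathfrak l_t(w,\psi)\,dt$, where
\[
\mathfrak l_t(w,\psi)=\int_Z\big(\mathbf A\,\mathbf Dw\cdot\mathbf D\psi-V_1w\psi\big)-\int_{\partial Z}V_2\,w\psi .
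\]
By \eqref{e:dot} and \eqref{e:jets}, up to terms in $\cS^{1/4}$ we have $V_1=2\sech^2\tau$ and $V_2=\tanh\tau_0$, and the symmetric matrix $\mathbf A$ is that of the quadratic form
\[
|\nabla_Zw|^2+\Big(R\dot w-\frac{Ra'}a\,\partial_\tau w\Big)^2 .
\]
So by \eqref{e:a}, on $\{r\le\delta t\}$ and for $\rho_1$ small,
\[
|\mathbf A-\mathrm{Id}|\le C_0\delta,\qquad|t\dot{\mathbf A}|\le C_0,\qquad|t\dot R|\le C_0R .
\]
The $\cS^{1/4}$ terms in $V_1$ and $V_2$, as well as $t\dot V_1$ and $t\dot V_2$, give bilinear forms of size $o(1)$ with respect to $\norm\cdot_Z$. This follows from \eqref{e:poincare} with $T\lesssim|\log t|$.

\emph{Step 2: three multipliers.} Define
\[
\mathcal D=\int t^{2\nu}\norm w_Z^2\,dt,\qquad\mathcal T=\int t^{2\nu}\int_ZR^2\dot w^2\,dt,\qquad\mathcal E=\mathcal D+\mathcal T .
\]
We write $\mathrm{Err}$ for any quantity bounded by $C(\mathcal R+\sqrt{\mathcal R\mathcal E})$. For a function $f(t)$, \eqref{e:Q} gives
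\begin{equation}\label{e:test}
\int f\,\mathfrak l_t(w,\psi)\,dt+\int f'\int_Z\mathbf A\,\mathbf Dw\cdot(0,R\psi)\,dt=-\int_Mf\psi\,Lw .
\end{equation}
First take $f=t^{2\nu}$ and $\psi=w$. This gives
\begin{equation}\label{e:first}
\int t^{2\nu}\,\mathfrak l_t(w,w)\,dt=\mathrm{Err}.
\end{equation}

Next take $f=t^{2\nu+1}$ and $\psi=\dot w$. The right hand side of \eqref{e:test} is $\mathrm{Err}$. By Step 1,
\[
\Big|\frac d{dt}\mathfrak l_t(w,w)-2\,\mathfrak l_t(w,\dot w)\Big|\le\frac{C_0}t\Big(\norm w_Z^2+\int_ZR^2\dot w^2\Big).
\]
Integrating by parts and using \eqref{e:first}, we see that the first term of \eqref{e:test} is at most $C_0\mathcal E+\mathrm{Err}$ in absolute value. The second term is at least $(2\nu+1)(\mathcal T-C_0\delta\mathcal E)$. Hence
\begin{equation}\label{e:second}
\mathcal T\le C_0\big(\delta+\nu^{-1}\big)\mathcal E+\mathrm{Err}.
\end{equation}

Finally take $f=t^{2\nu}$ and $\psi=\cJ w$, with $\cJ$ acting on each slice. For small $t$ this function is again supported in $\{r\le\delta t\}$. The operator $\cJ$ commutes with the dot. It is bounded for $\norm\cdot_Z$ and, uniformly in $t$, on $L^2(Z,R^2\,d\tau\,d\vartheta)$. So \eqref{e:test} gives $\int t^{2\nu}\mathfrak l_t(w,\cJ w)\,dt=\mathrm{Err}$, and Lemma \ref{l:slice}(i) yields
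\begin{equation}\label{e:third}
\mathcal D\le C_0\mathcal T+C_0\delta\mathcal E+\mathrm{Err}.
\end{equation}

Combining \eqref{e:second} and \eqref{e:third}, we get $\mathcal E\le C_0(\delta+\nu^{-1})\mathcal E+\mathrm{Err}$. We fix $\delta$ and $\nu_0$, in terms of $C_0$ only, so that the coefficient is at most $\frac12$. Then $\mathcal E\le C\mathcal R$. By symmetry and \eqref{e:cacc},
\begin{equation}\label{e:energy}
\norm{\rho^\nu\nabla\varphi}^2+\norm{\rho^\nu r^{-1}(1-\eta)\varphi}^2+\norm{\rho^\nu\varphi}_{L^2(\partial M)}^2\le C\mathcal R .
\end{equation}

\emph{Step 3: the lower order term.} Here we use that the horns have small capacity. Extend $\tilde\varphi=\eta\varphi$ by zero to $\R^3$, let $\mathfrak n=\norm{\rho^{\nu-1}\tilde\varphi}_{L^2(\R^3)}$, and let $v=\Pi_{\nu-1}(\rho^{2\nu-2}\tilde\varphi)$. Schur's test with the function $\rho^{-3/2}$ and \eqref{e:kernel} give $\norm{\rho^{-\nu-1}v}\le C\mathfrak n$. By interior estimates on dyadic annuli,
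\begin{equation}\label{e:v}
\sum_{i=0}^2\norm{\rho^{i-\nu-1}\nabla^iv}_{L^2(\R^3)}\le C\mathfrak n .
\end{equation}

Let $\theta$ be $0$ for $r\le t^{5/4}$, be $1$ for $r\ge t^{9/8}$ and outside the cones, and be affine in $\log r$ in between. Then $|\nabla\theta|\lesssim(r|\log t|)^{-1}$. When a dyadic annulus in $B_{\rho_1}$ is rescaled to unit size, both $\norm{\nabla\theta}_{L^2}$ and the measure of $\{\theta\ne1\}$ are therefore $o(1)$. Since $W^{2,2}\subset L^\infty\cap W^{1,6}$ in dimension $3$, \eqref{e:v} gives
\[
\norm{\rho^{-\nu}\nabla((1-\theta)v)}_{L^2(B_{\rho_1})}\le o(1)\,\mathfrak n .
\]
The support of $\theta$ lies in $O$, where $\tilde\varphi=\varphi$. Using \eqref{e:energy} and the first sentence of Step 1, we get
\[
\mathfrak n^2=-\int_{\R^3}\nabla\tilde\varphi\cdot\nabla v\le|Q(\varphi,\theta v)|+o(1)\,\mathfrak n\sqrt{\mathcal R}\le C\mathfrak n\,\norm{\rho^{\nu+1}L\varphi}+o(1)\,\mathfrak n\sqrt{\mathcal R}.
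\]
Moreover $\norm{\rho^{\nu-1}(1-\eta)\varphi}\le o(1)\sqrt{\mathcal R}$ by \eqref{e:energy}, because $r=o(\rho)$ where $\eta\neq1$. Thus
\[
\norm{\rho^{\nu-1}\varphi}\le C\norm{\rho^{\nu+1}L\varphi}+o(1)\sqrt{\mathcal R}.
\]
For $\rho_1$ small this gives $\mathcal R\le C\norm{\rho^{\nu+1}L\varphi}^2$, and \eqref{e:apriori} follows from \eqref{e:energy}.
\end{proof}

\section{The construction of the examples}\label{s:construction}

\subsection{The exact solution}
Fix an integer $\nu\ge\max\{\nu_0,14\}$. Let $\phi$ be given by Proposition \ref{p:approx} with $n=\nu+6$, and let $\rho_1$ be given by Proposition \ref{p:linear}. This order of choices is possible because $\nu_0$ does not depend on $\phi$.

Fix a small $c>0$. Let $|f|_{j,p}$ be the $C^{j,1/2}$ norm of $f$ on $\Omega\cap B_{cr(p)}(p)$ after this ball is rescaled to unit size, and set
\[
\norm f_{j,\sigma}=\sup_{p\in\Omega\cap B_{\rho_1/2}}|p|^{-\sigma}|f|_{j,p}.
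\]
We use the same notation on $\partial\Omega$. By \eqref{e:a} and \eqref{e:jets}, on the rescaled balls the domain, the field $Y$ and the coefficients of $r^2L$ and $r\cB$ satisfy uniform bounds of every order. These operators are uniformly elliptic and uniformly oblique.

\begin{lemma}\label{l:inverse}
There is a linear map $\mathcal G$ which assigns to $\mathfrak G$-invariant $f,g$ supported in $B_{\rho_1/4}$ an invariant solution $\psi$ of $r^2L\psi=f$, $r\cB\psi=g$ in $\Omega\cap B_{\rho_1}$, with
\[
\norm\psi_{2,\nu-3}\le C\big(\norm f_{0,\nu+4}+\norm g_{1,\nu+4}\big).
\]
\end{lemma}

\begin{proof}
Assume that the sum on the right equals $1$. Since $r\gtrsim\rho^{2+\epsilon}$, both $\rho^{1-\nu}r^{-2}f$ and $\rho^{-\nu}r^{-1}g$ are bounded. By \eqref{e:apriori} and the Riesz representation theorem there is an invariant $\psi$, depending linearly on $(f,g)$, with $\norm{\rho^{-\nu-1}\psi}\le C$ and
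\[
\int_M\psi\,L\varphi=\int_Mr^{-2}f\varphi+\int_{\partial M}r^{-1}g\varphi
\]
for all $\varphi$ as in Proposition \ref{p:linear}. By averaging over $\mathfrak G$, the identity also holds for $\varphi$ which are not invariant.

So $\psi$ solves the boundary value problem in the transposed sense. It is locally in $W^{1,2}$: its product with a cutoff having zero conormal derivative solves a problem with data in the dual of $W^{1,2}$, and hence agrees with a variational solution. By elliptic regularity \cite{GT} it is $C^{2,1/2}$ up to $\partial\Omega$, and
\[
|\psi|_{2,p}\lesssim r^{-3/2}\norm\psi_{L^2(\Omega\cap B_{2cr}(p))}+\rho^{\nu+4}\lesssim\rho^{\nu-3}.\qedhere
\]
\end{proof}

Let $N$ be the normal of $X_\phi$ and $\phi_*=\phi+\psi/(Y\cdot N)$. Write
\[
\mathcal M(\phi_*)=\mathcal M(\phi)+r^2L\psi+\mathcal N_0(\psi),\qquad\mathcal A(\phi_*)=\mathcal A(\phi)+r\cB\psi+\mathcal N_1(\psi).
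\]
The remainders vanish at $\psi=0$. They consist of the tangential terms in \eqref{e:linearization}, whose coefficients lie in $r^{-1}\cS^{\nu+6}$, and of $r$ times smooth expressions which are at least quadratic in $\mathbf j(X_{\phi_*}-X_\phi)$. If $\psi,\psi'$ are in the unit ball of $\norm\cdot_{2,\nu-3}$, then near the origin and for $i=0,1$,
\[
|\mathcal N_i(\psi)-\mathcal N_i(\psi')|_{i,p}\lesssim r^{-1}\rho^{2\nu-6}\norm{\psi-\psi'}_{2,\nu-3}\lesssim\rho^{\nu+5}\norm{\psi-\psi'}_{2,\nu-3}.
\]
Here we used $r^{-1}\lesssim\rho^{-3}$ and $\nu\ge14$. We also have $|\mathcal M(\phi)|_{0,p}+|\mathcal A(\phi)|_{1,p}\lesssim\rho^{\nu+5}$. With $\chi_2=\chi_0(\rho/\rho_2)$, the map
\[
\psi\longmapsto-\mathcal G\Big(\chi_2\big(\mathcal M(\phi)+\mathcal N_0(\psi)\big),\ \chi_2\big(\mathcal A(\phi)+\mathcal N_1(\psi)\big)\Big)
\]
therefore has size and Lipschitz constant $O(\rho_2)$ on the unit ball. For $\rho_2$ small it has a fixed point. The immersion $X=X_{\phi_*}$ solves \eqref{e:problem} on $\Omega\cap B_{\rho_2}$. It is smooth up to $\partial\Omega$ by elliptic regularity, and
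\begin{equation}\label{e:final}
|\phi_*|_{2,p}\lesssim\rho^{9/4-\epsilon}=o(a(\rho)).
\end{equation}

\subsection{The shape of the solution}
Outside $I$ we have $X(p)=(p,P_2a+\phi_*)$. On $I$ the map has the form $X=(t,R_*x/|x|,z_*)$. By \eqref{e:X0} and \eqref{e:final}, as $t\downarrow0$,
\begin{equation}\label{e:neck}
\frac{z_*}a-(\tau-\tau_0)\to0\ \text{ on }I,\qquad\frac{R_*}a-\cosh\tau\to0\ \text{ for bounded }\tau,
\end{equation}
uniformly and together with two derivatives $r\nabla$.

We claim that $\partial_\tau R_*>0$ for $\tau>\tau_0$. For $\tau\ge\tau_0+1$ this holds because $R_*=r+\chi a^2/(4r)$. For $\tau\le\tau_0+1$ and $\tau_0>0$ it follows from \eqref{e:neck}. If $\tau_0=0$, the condition $\beta=\pi/2$ says that the horizontal part of $X$ has zero Jacobian on $\partial\Omega$, that is $\partial_\tau R_*=0$ at $\tau=0$. Since $\partial_\tau^2R_*>0$ for $\tau\le1$ by \eqref{e:neck}, the claim holds in this case too.

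Let $D$ be the union of the $k$ horns $\{|x|<R_*(t,\tau_0,\vartheta)\}$. By the claim, in a small cylinder the interior of the image of $X$ is the graph of a smooth function $u$ over the complement of $\overline D$. This function solves the minimal surface equation and vanishes on $\partial D$. From \eqref{e:Pa}, \eqref{e:final} and \eqref{e:neck} we get $|u|\le C\rho^2$, and we get \eqref{e:blowup} with locally uniform convergence. Interior estimates make the convergence smooth.

On $I\setminus\partial\Omega$ we have $z_*>0$ by \eqref{e:neck}. Outside $I$ we have $\log(r/\rho)\ge-\frac14|\log\rho|-C$, so \eqref{e:Pa} gives $u>0$ wherever $h(p/\rho)\ge\frac12$. By \eqref{e:blowup}, the zero set of $u$ away from $\overline D$ is then a smooth surface asymptotic to $\{h=0\}$, on which $\nabla u\ne0$. This proves the description given in the introduction.

We dilate so that all of the above holds in $\bC_1$, which only changes the constant $a_0$ in the asymptotics. We let $V$ be the multiplicity one varifold formed by $\bG_u$ and $\bG_{-u}$ if $\beta_0=\pi/2$, and by $\bG_u$, $\bG_{-u}$ and $D\times\{0\}$ if $\beta_0=\pi/3$.

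\subsection{Stationarity and the tangent cone}
Let $\mathbf e$ be the outer unit normal of $D$ in $\pi_0$. The inner conormals of $\bG_{\pm u}$ along $\partial D$ are $\cos\beta_0\,\mathbf e\pm\sin\beta_0\,e_4$. Their sum is $0$ if $\beta_0=\pi/2$. If $\beta_0=\pi/3$ the sum is $\mathbf e$, which cancels the inner conormal of $D$. All the pieces are minimal, so $V$ is stationary in $\bC_1\setminus\{0\}$. Since $\nabla X$ is bounded, $\norm V(\bC_\varrho)\le C\varrho^3$. Cutting off a test field at distance $\varrho$ from the origin changes the first variation by $O(\varrho^2)$, so $V$ is stationary in $\bC_1$.

For the same reason, the part of $V$ in $\bC_\varrho$ lying over the $\delta\varrho$-neighborhood of $\Gamma$ has mass at most $C\delta^2\varrho^3$ when $\varrho$ is small. Away from $\Gamma$, the rescalings of each of the two graphs converge smoothly to $\pi_0$. Hence the tangent cone at $0$ is unique and equals $\pi_0$ with multiplicity $2$.

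\subsection{Topology in the case of catenoids}
Let $\beta_0=\pi/2$. The two graphs join along $\partial D\setminus\{0\}$ into a $C^1$ stationary hypersurface, which is therefore smooth. This gives the properly immersed minimal hypersurface $\Sigma$. As a manifold it is the double of $B_1\setminus(D\cup\{0\})$.

The function $|p|:\Sigma\to(0,1)$ is proper. It has no critical points on the two graphs. It has none on $\partial D$ either, since $|\dot R_*|=o(1)$ there. For the same reason each horn meets $\partial B_\varrho$ in a star-shaped disk. Each level set of $|p|$ is thus the double of a sphere with $k$ holes, a closed orientable surface of genus $k-1$. This proves (3).

Statement (4) follows from \eqref{e:neck}, from $a'\to0$, and from elliptic estimates. The product of a line and a catenoid is unstable, so every neighborhood of $0$ contains infinitely many disjoint unstable domains of $\Sigma$. Finally, the vertical lines through $D$ do not meet $\Sigma$, so $\Sigma$ is not a two-valued graph over any neighborhood of $0$ in $\pi_0$. This proves Theorem \ref{t:one}.

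\subsection{Stability in the case of floating disks}
Let $\beta_0=\pi/3$. The three conormals computed above form angles of $2\pi/3$. The surface $\partial D\setminus\{0\}$ is smooth and has finite area by \eqref{e:neck}. The piece $D\times\{0\}$ is flat. On each of the two graphs the vertical component of the upward normal is a positive Jacobi field, so each graph is stable. This proves Theorem \ref{t:two}.

\appendix
\section{The Jacobi operator of a slice}\label{a:slice}

\begin{proof}[Proof of Lemma \ref{l:slice}]
An even function is the sum of its mean in $\vartheta$ and of Fourier modes of order at least $2$. The two parts are orthogonal for $Q_0$ and for $\norm\cdot_Z$, and we treat them separately.

\emph{Functions with zero mean.} The positive function $\sech\tau$ solves $y''+(2\sech^2\tau-1)y=0$ and $\cB_0y=0$. Writing $\varphi=v\sech\tau$ and integrating by parts, we find
\[
Q_0(\varphi,\varphi)=\int_Z\big(\sech^2\tau\,(\partial_\tau v)^2+(\partial_\vartheta\varphi)^2-\varphi^2\big)\ge3\int_Z\varphi^2 .
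\]
By the trace inequality we also have $Q_0(\varphi,\varphi)\ge\frac12\int_Z|\nabla_Z\varphi|^2-C\int_Z\varphi^2$. So $Q_0$ is coercive on the even functions of $W^{1,2}(Z)$ with zero mean. This proves (i) for such functions, on which $\cJ$ is the identity. The Lax--Milgram theorem and elliptic regularity give a solution with
\[
\norm\psi_{W^{j+2,2}}\le C_j\big(\norm f_{W^{j,2}}+\norm g_{C^{j+1}}\big),
\]
and (ii) follows from the Sobolev embedding.

\emph{Functions of $\tau$.} For (ii) we solve the ordinary differential equation with $\psi(\tau_0)=0$ and $\psi'(\tau_0)=g$. The estimate follows from variation of constants with the fundamental system $\tanh\tau$, $\zeta$.

For (i), let $\mathcal X$ be the Hilbert space of functions of $\tau$ with $\norm\varphi_Z<\infty$. Smooth compactly supported functions are dense in $\mathcal X$. Since $\varphi(\tau)^2\le C(1+\tau)\norm\varphi_Z^2$, the form $Q_0$ is a compact perturbation of the inner product. Its kernel is trivial, because an element of the kernel is a multiple of $\zeta$, and $\zeta\notin\mathcal X$. It is nonnegative on the hyperplane $\{\varphi(\tau_0)=0\}$, because $\tanh\tau$ is a positive solution of $L_0y=0$ on $(\tau_0,\infty)$. Finally, $Q_0(1,1)<0$. Hence $Q_0$ is nondegenerate and has index one.

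By density we can choose $\xi\in C_c^\infty([\tau_0,\infty))$ with $Q_0(\xi,\xi)=-1$ and $\cB_0\xi=0$. Then $Q_0$ is coercive on the $Q_0$-orthogonal complement of $\xi$. Write $\varphi=\varphi^\perp+\alpha\xi$ with $\varphi^\perp$ in this complement, so that $\alpha=-Q_0(\varphi,\xi)=\int_Z\varphi\,L_0\xi$. With $\xi^*=2L_0\xi$ we have $\cJ\varphi=\varphi^\perp-\alpha\xi$, and
\[
Q_0(\varphi,\cJ\varphi)=Q_0(\varphi^\perp,\varphi^\perp)+\alpha^2\ge c\norm\varphi_Z^2 .\qedhere
\]
\end{proof}

\end{document}
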